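\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Int}{\mathrm{int}\,}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}

\begin{document}
\sloppy

\title[Invariant measures and common fixed points]{Commuting homeomorphisms of the plane that preserve a probability measure have a common fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finitely many commuting orientation-preserving homeomorphisms of the plane which preserve a Borel probability measure have a common fixed point. No smoothness and no condition at infinity is assumed. This answers a question of B\'eguin, Le Calvez, Firmo and Miernowski. Unless the measure is carried by the common fixed points, we find a compact set of common fixed points that is invariant under the whole measure-preserving centralizer.
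\end{abstract}

\maketitle

\section{Introduction}

By Brouwer's theorem, an orientation-preserving homeomorphism of the plane with an invariant probability measure has a fixed point. We prove the same statement for actions of $\ZZ^n$. We first describe what was known.

\subsection{Fixed points forced by topology}

On a closed surface of non-zero Euler characteristic, every continuous action of $\RR^n$ has a fixed point (Lima \cite{Lima}). For $\ZZ^n$, Bonatti \cite{Bonatti} found a common fixed point for commuting diffeomorphisms of $\SS^2$ that are $C^1$-close to the identity. Handel \cite{Handel}, and then Franks, Handel and Parwani \cite{FHP}, removed the closeness assumption: an abelian group of orientation-preserving $C^1$-diffeomorphisms of $\SS^2$ has a subgroup of index at most two with a fixed point. Rib\'on \cite{Ribon} treated nilpotent groups of diffeomorphisms.

\subsection{Fixed points forced by recurrence}

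In the plane some recurrence is needed. The basic result is the following.

\begin{thm}[Franks, Handel, Parwani \cite{FHP}]\label{t.FHP}
A finitely generated abelian group of orientation-preserving $C^1$-diffeomorphisms of $\RR^2$ that preserves a non-empty compact set has a fixed point.
\end{thm}

Such a group preserves a probability measure on the compact set. A measure with unbounded support is a much weaker hypothesis, and this led to the following question.

\begin{quest}[B\'eguin, Le Calvez, Firmo, Miernowski \cite{BLFM}]\label{q.main}
Must finitely many commuting orientation-preserving homeomorphisms of $\RR^2$ with a common invariant probability measure share a fixed point?
\end{quest}

In \cite{BLFM} the answer is shown to be yes for $C^1$-diffeomorphisms that satisfy two further conditions. Condition (P1) bounds the linking numbers of all pairs of fixed points. Condition (P2) asks that the fixed points near infinity all make the same number of turns. Either one can fail for a smooth diffeomorphism. Later work on nilpotent groups \cite{FRV,FLR} keeps, to our knowledge, a regularity assumption together with a bounded orbit or some control of linking. As far as we know, Question~\ref{q.main} was open even for two $C^\infty$-diffeomorphisms.

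\subsection{Statement of the results}

\begin{thm}\label{t.main}
Let $f_1,\dots,f_n$ be commuting orientation-preserving homeomorphisms of $\RR^2$ that preserve a Borel probability measure $\mu$.
\begin{enumerate}
\item They have a common fixed point.
\item If $\mu$ is not carried by the common fixed points, there is a non-empty compact set of common fixed points that is invariant under every homeomorphism which commutes with $f_1,\dots,f_n$ and preserves $\mu$.
\end{enumerate}
\end{thm}

For $n=1$, assertion (2) is the first part of the main theorem of \cite{BLFM}, freed from (P1) and (P2). Brouwer's theorem says that without a fixed point all orbits escape. The version for $\ZZ^n$ is escape in density.

\begin{coro}\label{c.escape}
Let $f_1,\dots,f_n$ be commuting orientation-preserving homeomorphisms of $\RR^2$ with no common fixed point. For every compact set $K$,
$$\lim_{N\to\infty}\ \sup_{x\in\RR^2}\ \frac1{N^n}\,\#\bigl\{v\in\{1,\dots,N\}^n:\ f_1^{v_1}\cdots f_n^{v_n}(x)\in K\bigr\}=0.$$
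\end{coro}

Otherwise a vague limit of averages along pieces of orbits would be a non-zero finite invariant measure. Removing a fixed point from the sphere gives a second consequence.

\begin{coro}\label{c.sphere}
If finitely many commuting orientation-preserving homeomorphisms of $\SS^2$ have exactly one common fixed point, then the Dirac mass at this point is their only common invariant probability measure.
\end{coro}

The main idea is that (P1) is needed only at two well-chosen fixed points, and that every homeomorphism with a non-trivial invariant measure has such a pair (Proposition~\ref{p.pair}). We find the pair by a trace computation in the Floer complex of a conservative modification of the homeomorphism. This leads to a compact invariant set. To finish we need Theorem~\ref{t.FHP} for homeomorphisms, so we prove that as well (Proposition~\ref{p.compact}).

\subsection{Questions and problems}

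\noindent\textbf{1.} The measure cannot be replaced by a point that is recurrent for each $f_i$; see the appendix. We do not know whether a point that is recurrent for every element of the group is enough.

\noindent\textbf{2.} Does Theorem~\ref{t.main} hold for nilpotent groups?

\noindent\textbf{3.} Proposition~\ref{p.pair} is a purely topological statement. It would be good to have a proof without Floer theory.

\subsection{Plan of the paper}

Section~\ref{s.reduction} reduces Theorem~\ref{t.main} to two propositions, and Section~\ref{s.tools} states the results that we quote. Sections~\ref{s.tame} and~\ref{s.pair} prove the first proposition. Section~\ref{s.compact} proves the second.

\section{Reduction to two statements}\label{s.reduction}

Homeomorphisms preserve the orientation, except possibly the elements of the groups called $Z$. We write $\SS^2=\RR^2\cup\{\infty\}$. A set is \emph{free} if it is disjoint from its image.

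\subsection{Rotation numbers}

Let $f$ be a homeomorphism of $\SS^2$. A \emph{cycle} of length $n\ge1$ consists of points $x,f(x),\dots,f^n(x)$ and a path $\sigma$ from $f^n(x)$ to $x$. A periodic orbit, with a constant path, is a cycle. So is a return of a point to a free disc, with $\sigma$ in the disc.

Let $a\ne b$ be fixed points that the cycle avoids. Let $\wt f$ be a lift of $f$ to the universal cover of $\SS^2\setminus\{a,b\}$, and let $T$ be the deck transformation given by a positive loop around $a$. The lift of $\sigma$ that starts at $\wt f^n(\wt x)$ ends at $T^\alpha(\wt x)$ for some integer $\alpha$. The \emph{rotation number} of the cycle is $\rho_{ab}=\alpha/n$. A change of lift adds the same integer to all rotation numbers.

In the mapping torus $M_f=\SS^2\times\RR/\bigl((y,t+1)\sim(f(y),t)\bigr)$, which is homeomorphic to $\SS^2\times\SS^1$, a cycle is a loop. The integer $\alpha$ is its intersection number with a $2$-chain bounded by the loops of $a$ and $b$, and the lifts correspond to the homology classes of such chains. We use two elementary facts.

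\smallskip
\noindent\textbf{(R1)} The integer $\alpha$ is a locally constant function of $f$, $a$, $b$ and the cycle. For suitable lifts, $\rho_{ab}+\rho_{bc}=\rho_{ac}$.

\smallskip
\noindent\textbf{(R2)} Let $\delta$ be a path from $a$ to $b$, and let $E$ be a disc containing $\delta\cup f(\delta)$. Then $\rho_{ab}$ takes one and the same integer value on all cycles whose points avoid $E$ and whose path avoids $\delta$.

\smallskip
\noindent For (R2), take the band $\delta\times[0,1]$ and close it by a chain in $E$ placed just below the level of the paths $\sigma$.

A fixed point $a$ is \emph{tame} if it is isolated in $\Fix(f)$, or if $\rho_{ab}$ is bounded on the fixed points near $a$. By (R1) this does not depend on $b$. It depends only on the germ of $f$ at $a$. The notion is a local form of the weak boundedness property of Wang \cite{Wang}.

Given a free disc, we write $\tau(x)$ for the first return time of $x$ to its interior, and $\alpha(x)$ for the integer attached to this return.

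\subsection{The two statements}

\begin{prop}\label{p.pair}
Let $f$ be a homeomorphism of $\SS^2$ that preserves a probability measure $\mu$, and let $U$ be a closed free disc with $\mu(\Int U)>0$. There are two distinct tame fixed points $a,b$ and a lift for which $0\le\alpha\le\tau$ almost everywhere on $\Int U$, and
$$0<\int_{\Int U}\alpha\,d\mu<\int_{\Int U}\tau\,d\mu .$$
\end{prop}

\begin{prop}\label{p.compact}
Let $G=\ZZ^n$ act on the plane by homeomorphisms. Let $Z$ be a group of homeomorphisms that contains and centralizes the image of $G$. If $Z$ preserves a non-empty compact set, then some fixed point of $G$ has a bounded $Z$-orbit.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t.main}, assuming the two propositions]
We may assume that $\mu$ is not carried by $\Fix(f)$, where $f$ is one of the $f_i$. Let $Z$ be the group of homeomorphisms that commute with all the $f_i$ and preserve $\mu$. By Proposition~\ref{p.compact}, it is enough to show that $Z$ preserves a non-empty compact set. The first-return argument below is that of \cite[Section 5]{BLFM}, applied to one pair of fixed points.

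Take $U$, and then $a,b$, as in Proposition~\ref{p.pair}. Since $a$ and $b$ are tame, there is an integer $M$ with $|\rho_{ab}|\le M$ on $\Fix(f)\setminus\{a,b\}$. Let $V$ be any free open disc, and put $V^*=\bigcup_jf^j(V)$. By Theorem~\ref{t.Franks} below, the function $\alpha/\tau$ on $V$ has oscillation at most $2M+3$. By Kac's lemma, $\alpha$ is therefore integrable. The ratio of the Birkhoff averages of $\alpha$ and $\tau$ defines an invariant function $\rho$ almost everywhere on $V^*$, and
$$\int_{V^*}\rho\,d\mu=\int_V\alpha\,d\mu,\qquad\int_{V^*}|\rho|\,d\mu\le\int_V|\alpha|\,d\mu .$$
The value $\rho(x)$ is the limit of the rotation numbers of closer and closer returns of $x$, so it does not depend on $V$. Thus $\rho$ is defined almost everywhere off $\Fix(f)$. Taking $V=\Int U$, we see that $\rho$ is not almost everywhere equal to a single integer.

We claim that the closure $\Omega$ of the $Z$-orbit of $(a,b)$ in $\SS^2\times\SS^2$ does not contain $(\infty,\infty)$. Suppose that $(z_ka,z_kb)\to(\infty,\infty)$ with $z_k\in Z$. By (R2) we can choose lifts for the pairs $(z_ka,z_kb)$ so that each cycle in $\RR^2$ has rotation number $0$ when $k$ is large. Let $\alpha_k$ and $\rho_k$ be the corresponding functions. Then $\rho_k=\pm\rho\circ z_k^{-1}+m_k$ with $m_k\in\ZZ$.

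Fix a free open disc $V\subset\RR^2$ of positive measure. For each returning $x\in V$ we have $\alpha_k(x)=0$ when $k$ is large. The oscillation bound is invariant under conjugation and under change of lift, so $|\alpha_k|\le(2M+3)\tau$ on $V$ for large $k$. By dominated convergence, $\int_{V^*}|\rho_k|\,d\mu\to0$. Countably many free discs cover $\RR^2\setminus\Fix(f)$, so $\rho_k\to0$ in measure on this set. But $z_k$ preserves $\mu$, so $\rho_k$ has the same distribution as $\pm\rho+m_k$. Hence $\rho$ is almost everywhere equal to a single integer. This contradiction proves the claim.

If no pair in $\Omega$ has a coordinate equal to $\infty$, the first projection of $\Omega$ is a compact $Z$-invariant subset of $\RR^2$. Otherwise, the points $x$ such that $(x,\infty)$ or $(\infty,x)$ lies in $\Omega$ form such a subset.
\end{proof}

\section{Tools}\label{s.tools}

\begin{thm}[Franks \cite{Franks}]\label{t.Franks}
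Let $a,b$ be fixed points of a homeomorphism of $\SS^2$, and let $k\in\ZZ$. If a free open disc has a return with $\rho_{ab}\le k$ and a return with $\rho_{ab}\ge k$, then some fixed point has $\rho_{ab}=k$.
\end{thm}

A closed set of fixed points is \emph{unlinked} if the homeomorphism is isotopic to the identity relative to it. On $\SS^2$, any three fixed points form an unlinked set.

\begin{thm}[B\'eguin, Crovisier, Le Roux \cite{BCLR}; Le Calvez \cite{LeCalvez}]\label{t.foliation}
For a homeomorphism of $\SS^2$, every continuum of fixed points is unlinked, and every unlinked set lies in a maximal one $X$. Given an isotopy relative to $X$, there is an oriented foliation of $\SS^2\setminus X$ such that every trajectory is homotopic in $\SS^2\setminus X$, with fixed endpoints, to a positively transverse path.
\end{thm}

A finite measure is \emph{good} if it has no atom, charges every open set and does not charge the boundary.

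\begin{thm}[Oxtoby, Ulam \cite{OU}; Oh \cite{Oh}]\label{t.OU}
Two good measures of the same mass on $\SS^2$, or on a closed disc, are related by a homeomorphism. It can be chosen to be the identity on the boundary and to realize any given bijection between two finite sets of interior points. Every area-preserving homeomorphism of $\SS^2$ is a uniform limit of area-preserving diffeomorphisms.
\end{thm}

Let $\varphi$ be a diffeomorphism of $\SS^2$ with non-degenerate fixed points that preserves an area form $\omega$ of total area $1$. Let $(J_t)_{t\in\RR}$ be compatible complex structures with $J_t=\varphi_*J_{t+1}$. A \emph{strip} from $a$ to $b$ is a map $u:\RR^2\to\SS^2$ with
$$\partial_su+J_t(u)\partial_tu=0,\qquad u(s,t)=\varphi(u(s,t+1)),$$
which tends to the fixed points $a$ and $b$ as $s\to-\infty$ and $s\to+\infty$. Its energy is $E(u)=\int_{\RR\times[0,1]}u^*\omega$.

\begin{thm}[Floer \cite{Floer}; see also \cite{FHS} and {\cite[Chapter 12]{MS}}]\label{t.Floer}
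For generic $(J_t)$, the fixed points of $\varphi$ generate a $\ZZ/4$-graded complex over $\QQ$ whose homology is $H_*(\SS^2;\QQ)$. For generic $x\in\SS^2$, the signed count of the strips of index $2$ with $u(0,0)=x$ is a chain map $\Pi$, and $\Pi^2$ induces the identity on homology. If strips of index $2$ go from $a$ to $b$ and from $b$ to $a$, their energies add up to $1$. Genericity can be achieved while $(J_t)$ is prescribed on a compact subset of $M_\varphi$ that avoids the loops of the fixed points.
\end{thm}

The statement on $\Pi^2$ is the relation $[\mathrm{pt}]*[\mathrm{pt}]=q[\SS^2]$ in quantum homology, with $q$ set to $1$.

We use the Nielsen--Thurston theory of punctured spheres, including the following facts; see \cite{Ivanov} and \cite[Section 2]{FHP}.

\begin{thm}\label{t.Thurston}
\begin{enumerate}
\item A mapping class that fixes finitely many curves preserves the subsurface they fill, and is periodic on it.
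\item A pseudo-Anosov class generates a subgroup of finite index in its centralizer.
\item An irreducible abelian group of mapping classes is realized by a finite or virtually cyclic group of periodic and pseudo-Anosov homeomorphisms.
\item If $g$ is a product of powers $n_j$ of Dehn twists about disjoint curves $\gamma_j$, then for all curves $\gamma,\gamma'$ we have $i(g\gamma,\gamma')\ge\sum_j(|n_j|-2)\,i(\gamma,\gamma_j)\,i(\gamma_j,\gamma')-i(\gamma,\gamma')$.
\end{enumerate}
\end{thm}

We also use the theorem of Brown and Kister \cite{BK}: an orientation-preserving homeomorphism preserves each component of the complement of its fixed point set.

\section{Tame fixed points are dense}\label{s.tame}

\begin{lem}\label{l.tame}
For every homeomorphism $f$ of $\SS^2$, the tame fixed points are dense in $\Fix(f)$.
\end{lem}

\begin{proof}
Suppose that an open set $O$ meets $\Fix(f)$ and contains no tame point. Assume that a continuum of fixed points in $O$ contains two points $a,b$. It is unlinked and its complementary components are simply connected. So $\rho_{ab}$ vanishes at all other fixed points for a suitable lift, and $a$ is tame. Hence $\Fix(f)\cap O$ is totally disconnected.

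Choose a small closed disc $B\subset O$ that contains a fixed point $p$ and has no fixed point on its boundary. Tameness is a local property, so we may change $f$ outside $B$. We assume that $B\subset\RR^2$ and that $f(z)=-z$ near $\infty$.

The function $\rho_{p\infty}$ is bounded on the fixed points in $\RR^2\setminus B$. Since $p$ is not tame, there is a fixed point $d\in B$ at which $\rho_{p\infty}$ exceeds this bound in absolute value. Let $X$ be a maximal unlinked set containing $p,d,\infty$. The function $\rho_{p\infty}$ is constant on $X\setminus\{p,\infty\}$, so $X\subset B\cup\{\infty\}$. Thus $X$ is totally disconnected.

Fix an isotopy relative to $X$ and a foliation as in Theorem~\ref{t.foliation}. Each $q\in X$ is accumulated by periodic points whose closed trajectories are small and wind around $q$. For $q\in B$ this holds because $q$ is not tame. For $q=\infty$ the points of period two have this property.

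Cover $X$ by $m\ge3$ disjoint closed discs $B_j$ that meet $X$ and whose boundaries avoid $X$. The indices of the foliation along these boundaries add up to $2$. We get a contradiction by showing that each is at least $1$.

Take the cover of $\SS^2\setminus X$ with fundamental group $\pi_1(B_j\setminus X)$, and put back the points of $X\cap B_j$. The result is a plane $P$, made of $B_j$ and an open collar. The foliation lifts to $P$ with no singularity in the collar. A small closed trajectory around $q\in X\cap B_j$ is freely homotopic to a transverse loop. This loop lifts to a transverse loop in $P$ with non-zero winding number around $q$, and hence around nearby points of $X$.

By compactness, some combination of finitely many such loops, with positive integer coefficients, has non-zero winding number around every point of $X\cap B_j$. Put it in general position and resolve its crossings. We get disjoint simple transverse loops, and every point of $X\cap B_j$ is enclosed by one of them. Each outermost loop has index $1$. So the index along $\partial B_j$ is the number of outermost loops, which is at least $1$.
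\end{proof}

\section{Proof of Proposition~\ref{p.pair}}\label{s.pair}

\subsection{The conservative case}

The use of holomorphic curves to control linking goes back to Hofer, Wysocki and Zehnder \cite{HWZ}. For surface maps it was developed by Bramham \cite{Bramham} and Connery-Grigg \cite{CG}. One strip bounds rotation numbers from one side. We use a trace to find two strips with the same ends, which bound them from both sides.

\begin{lem}\label{l.conservative}
Let $F$ be a homeomorphism of $\SS^2$ that preserves a good measure, and let $C$ be a finite set of fixed points. Let $O_1,\dots,O_r$ be distinct periodic orbits of period at least $2$, with weights $w_i>0$ of sum $1$. Let $D$ be a free open disc with
$$\varepsilon:=\sum_iw_i\,\frac{\#(O_i\cap D)}{\#O_i}>0.$$
Then there are fixed points $a\ne b$ and a lift such that $\rho_{ab}$ lies in $[0,1]$ on each $O_i$ and at each point of $C\setminus\{a,b\}$, and
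$$\frac\varepsilon3\le\sum_iw_i\,\rho_{ab}(O_i)\le1-\frac\varepsilon3 .$$
\end{lem}

\begin{proof}
Shrink $D$ to a smooth closed free disc whose interior contains the same points of the $O_i$. By Theorem~\ref{t.OU}, after a conjugation $F$ is a uniform limit of diffeomorphisms $\varphi$ that preserve an area form $\omega_0$ of area $1$. By uniformly small area-preserving perturbations we arrange that:
\begin{itemize}
\item $\varphi$ agrees with $F$ on $C$ and on the $O_i$;
\item $\varphi^{\#O_i}$ is the identity near $O_i$;
\item the fixed points of $\varphi$ are non-degenerate, and $D$ is free for $\varphi$.
\end{itemize}
Let $\zeta_i$ be a non-negative invariant $2$-form of integral $1$, supported very near $O_i$. For small $\kappa>0$, the form $\omega=(1-\kappa)\sum w_i\zeta_i+\kappa\omega_0$ is an invariant area form, and $\omega(D)\ge(1-\kappa)\varepsilon$.

Identify $(D,\omega)$ with a round disc of radius $\varrho$ in $\mathbb C$. Prescribe $J_t$ to be the standard structure on $D$ for $|t|\le1/2$. This is compatible with $J_t=\varphi_*J_{t+1}$ because $D$ is free. Take the point $x$ of Theorem~\ref{t.Floer} close to the centre of $D$.

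\emph{Two strips.} By the Hopf trace formula, the alternating trace of $\Pi^2$ on the complex equals its alternating trace on homology, which is $\pm2$. So $\Pi^2$ has a non-zero diagonal entry. There are therefore fixed points $a,b$, a strip $u_1$ from $a$ to $b$, and a strip $u_2$ from $b$ to $a$, with $u_1(0,0)=u_2(0,0)=x$ and $E(u_1)+E(u_2)=1$.

\emph{Their energy.} Let $u$ be one of them, and write $z=s+it$. On the set
$$\Omega=\{z:\ |t|<1/2,\ u(z)\in\Int D,\ u(\bar z)\in\Int D\}$$
the map $z\mapsto\bigl(u(z),\ol{u(\bar z)}\bigr)$ is holomorphic. It is a proper map to the bidisc, because $D$ is free and contains no fixed point. It is not constant near $0$, by unique continuation. By Lelong's inequality its area is at least $\pi(\varrho-|x|)^2$. This area is $2\int_\Omega u^*\omega$. Hence $E(u)\ge\omega(D)/3$.

\emph{Rotation numbers.} The map $(s,t)\mapsto(u_l(s,t),t)$ defines a $2$-chain $A_l$ in $M_\varphi$, bounded by the loops of $a$ and $b$. Invariant $2$-forms on $\SS^2$ are closed forms on $M_\varphi$. Since $0<E(u_1)<1$, the chain $A_1$ is not a cycle, so $a\ne b$. The cycle $A_1+A_2$ has area $1$, so it is homologous to the fibre $\SS^2$.

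Constant maps solve the same differential equation as the strips. By the similarity principle \cite{FHS}, a periodic orbit other than $a$ and $b$ therefore meets $A_1$ and $A_2$ only positively, with the orientation for which the fibre meets it positively. The two intersection numbers add up to its period. So, after exchanging the names $a$ and $b$ if necessary, $A_1$ defines a lift for which every such orbit has $\rho_{ab}\in[0,1]$.

Moreover $\int_{A_1}\zeta_i=\rho_{ab}(O_i)$. The two numbers $\int_{A_l}\omega_0$ are non-negative and have sum $1$. Thus $E(u_1)\le(1-\kappa)\sum w_i\rho_{ab}(O_i)+\kappa$, and
$$\sum w_i\rho_{ab}(O_i)\ge\frac\varepsilon3-\frac\kappa{1-\kappa}.$$
The strip $u_2$ gives the same bound for $1-\sum w_i\rho_{ab}(O_i)$.

Finally let $\varphi\to F$ and $\kappa\to0$. Along a subsequence the numbers $\rho_{ab}(O_i)$ are constant, and $a,b$ converge to fixed points of $F$. The limits are distinct by (R2), because the weighted mean is not an integer. Now apply (R1).
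\end{proof}

\subsection{Removing dissipation}

A \emph{brick decomposition} of $\SS^2$ is given by a finite trivalent graph, the \emph{skeleton}, such that the closures of the complementary components, the \emph{bricks}, are closed discs. A connected union of bricks is a subsurface. Its complement is therefore a finite union of open discs with disjoint closures. Write $\beta\to\beta'$ if $f(\Int\beta)$ meets $\Int\beta'$.

Let $f$ and $U$ be as in Proposition~\ref{p.pair}. Let $R$ be the set of points of $\Int U$ that return to $\Int U$ infinitely often in both directions of time, and let $R^*=\bigcup_jf^j(R)$.

\begin{lem}\label{l.bricks}
Let $P\subset R^*$ and $C\subset\Fix(f)$ be finite, and let $\eta>0$. There is a brick decomposition whose skeleton avoids $P\cup C$ and which has the following properties.
\begin{enumerate}
\item The graph of arrows is strongly connected.
\item One free brick $D$ contains $U$ in its interior. Every point of $P$ lies in a free brick.
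\item Every brick that is not free has diameter less than $\eta$, or lies in a closed disc $\Delta^+$ of the following kind. It is disjoint from $U$. It contains an open disc $\Delta$ that is disjoint from $R^*$ and has a fixed point in its closure. The set $\Delta^+\cup f(\Delta^+)$ lies in a disc $E$ with $E\cap P=\emptyset$ and $E\cap C\subset\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $P$ meets $f^{-1}(R)$. Enlarge $U$ continuously until it first touches its image. We get a closed disc with free interior and with two boundary points $q$ and $f(q)$. Divide the rest of the sphere into small bricks, with $q$ and $f(q)$ not at vertices. Then push the boundary of the disc slightly inward.

This gives a free brick $D$ with $U\subset\Int D$, and bricks $\beta_+,\beta_-$ adjacent to $D$ with $D\to\beta_+$ and $\beta_-\to D$. We choose the skeleton to avoid $P\cup C$. We take the small bricks of diameter less than $\eta$ and less than the diameters of $f^{\pm1}(U)$, and so small that those meeting $P$ are free.

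\emph{First stage.} Let $N$ be the union of $D$ and the bricks that can be reached from $D$ by arrows. Then $f(N)\subset N$. The component of $N$ that contains $D$ also contains $\beta_+$, which meets $f(D)$. So this component is mapped into itself, and it is all of $N$. Each point of $R^*$ is an arbitrarily high forward iterate of a point of $\Int D$. Hence $R^*\subset f^i(\Int N)$ for every $i\in\ZZ$.

If $\Delta$ is a component of $\SS^2\setminus N$, then $f^{-1}(\Delta)$ lies in another such component $\Delta^\flat$, possibly equal to $\Delta$. Thus $\Delta\subset f(\Delta^\flat)$.

Consider each $\Delta$ that is periodic under $\Delta\mapsto\Delta^\flat$. The set $f(\Int D)$ meets the skeleton and is disjoint from $f(\ol{\Delta^\flat})$. Follow an arc of the skeleton from $\partial\Delta$ towards $f(\Int D)$, without using a chosen common edge of $D$ and $\beta_-$. This is possible because the skeleton stays connected when one edge is deleted. Stop just after the arc first leaves $f(\ol{\Delta^\flat})$. Prolong it slightly, so that it ends in the image of the interior of a brick of $N$. Let $\Delta^+$ be the union of $\ol\Delta$ and a very thin neighbourhood of this arc. Declare $\Delta^+$ to be a single brick, and trim the other bricks accordingly.

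The disc $\Delta^+$ lies in an arbitrarily small neighbourhood of $f(\ol{\Delta^\flat})$, so the new bricks are disjoint. If the arcs are thickened little enough, all old arrows persist and $U\cup P$ is untouched. Every $\Delta^+$ receives an arrow from $N$. A brick in a non-periodic $\Delta$ receives an arrow from a brick that meets $\Delta^\flat$. So every brick can now be reached from $D$.

If $\Delta^\flat\ne\Delta$, then $\ol{\Delta^\flat}$ is free, since its preimage lies in $\ol{\Delta^{\flat\flat}}$. Hence $\Delta^+$ is free. If $\Delta^\flat=\Delta$, then $f^{-1}(\ol\Delta)\subset\ol\Delta$, so $\ol\Delta$ contains a fixed point. Let $E$ be a small disc neighbourhood of $f^2(\ol\Delta)$. The set $f^2(\ol\Delta)$ avoids $R^*$, and the fixed points in it lie in $\ol\Delta$. So $E$ is as in (3).

\emph{Second stage.} Repeat the construction for $f^{-1}$, starting from the new decomposition and the bricks from which $D$ can be reached. Their union is connected, because $D$ is still adjacent to the brick that contains what is left of $\beta_-$. The set $f^{-1}(\Int D)$ still meets the skeleton, because it meets a small brick at a point of $P$. When $f(\Delta)\subset\Delta$, take for $E$ a small disc neighbourhood of $f^{-1}(\ol\Delta)$. Merging bricks and trimming them slightly destroys no arrow. So in the end every brick can be reached from $D$ and leads to $D$.
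\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Proposition~\ref{p.pair}]
Two nearby points of $R$ with the same return time have the same $\alpha$, for every pair of fixed points and every lift. So, up to a null set, $R$ is a countable disjoint union of Borel sets $R_i$ of mass $m_i>0$, on each of which $\tau$ and all the functions $\alpha$ are constant. Choose $x_i\in R_i$, let $\tau_i=\tau(x_i)$, and call its first return the \emph{$i$-th cycle}. We have $\sum m_i\tau_i\le1$. Let $(c_j)$ be a dense sequence in $\Fix(f)$.

\emph{Step 1: a conservative map.} Fix $k$. Apply Lemma~\ref{l.bricks} with $P$ the set of points of the first $k$ cycles, $C=\{c_1,\dots,c_k\}$, and $\eta$ small. Every arrow lies on a closed path of arrows. Adding up such paths, we get positive numbers $m(\beta,\beta')$ on the arrows, with equal incoming and outgoing sums at each brick. Spread the mass $m(\beta,\beta')$ uniformly on $\Int\beta\cap f^{-1}(\Int\beta')$. We get a good measure $\omega$. The measures $\omega$ and $f_*\omega$ do not charge the skeleton, and they give the same mass to each brick.

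By Theorem~\ref{t.OU} there is a homeomorphism $h$ that fixes the skeleton, preserves each brick, and satisfies $h_*f_*\omega=\omega$. We may also ask that $h$ fix $C$, and that for $i\le k$ it fix $f^j(x_i)$ for $0<j<\tau_i$ and send $f^{\tau_i}(x_i)$ to $x_i$. These conditions are compatible, because the first return map is injective.

The map $F=h\circ f$ preserves $\omega$. It has periodic orbits $O_i\ni x_i$ of period $\tau_i$, and $D$ is free for it. Apply Lemma~\ref{l.conservative} with weights proportional to $m_i\tau_i$, so that $\varepsilon\ge m_1$. Let $a',b'$ be the resulting fixed points of $F$.

\emph{Step 2: back to $f$.} The brick $\beta$ that contains $a'$ is not free for $f$. There are two cases.

If $\beta$ is small, there is a fixed point $a_k$ of $f$ near it. Join $a'$ to $a_k$ by a short path $\delta$. If $\eta$ is small enough, $\beta\cup\delta$ and its image lie in a disc $E_k$ of diameter less than $1/k$ that avoids $U\cup P$.

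Otherwise $\beta\subset\Delta^+$, as in Lemma~\ref{l.bricks}(3). We call this the \emph{trapping case}. Let $a_k$ be any fixed point of $f$ in $\ol\Delta$, join $a'$ to $a_k$ by a path $\delta$ in $\Delta^+$, and put $E_k=E$.

Define $b_k$ and $E_k'$ from $b'$ in the same way.

An isotopy from the identity to $h$ that preserves each brick identifies $M_F$ with $M_f$. An orbit of $F$ becomes an orbit of $f$ with a jump inside a brick at each step. The jumps of $O_i$ take place in free bricks, which contain neither $a'$ nor $b'$. So the loop of $O_i$ is homotopic to the loop of the $i$-th cycle in the complement of the loops of $a'$ and $b'$. The same applies to the loop of $c_j$ if $c_j\notin E_k\cup E'_k$. As in (R2), the loop of $a'$ is then homotopic to that of $a_k$ in the complement of all these loops, and likewise for $b'$.

Intersection numbers are unchanged by these homotopies. Hence $a_k\ne b_k$, and for a suitable lift the integers $\alpha_i^k$ of the cycles around $(a_k,b_k)$ satisfy
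\begin{equation}\label{e.bounds}
0\le\alpha_i^k\le\tau_i\quad(i\le k),\qquad
\frac{m_1}3\le\frac{\sum_{i\le k}m_i\alpha^k_i}{\sum_{i\le k}m_i\tau_i}\le1-\frac{m_1}3 .
\end{equation}
Moreover $\rho_{a_kb_k}(c_j)\in\{0,1\}$ whenever $j\le k$ and $c_j\notin E_k\cup E_k'$.

\emph{Step 3: the limit.} Pass to a subsequence along which the case that occurs for $a'$ is always the same, and each $c_j$ is eventually always inside or always outside $E_k$. Say that $a'$ is \emph{persistent} if we are in the trapping case and some $c_j$ is eventually inside $E_k$. We then choose $a_k$ to be this $c_j$ for all large $k$. Do the same for $b'$.

After a further extraction, $a_k\to a$, $b_k\to b$, and each $\alpha^k_i$ is eventually equal to an integer $\alpha_i\in[0,\tau_i]$. By \eqref{e.bounds} and dominated convergence,
$$0<\sum m_i\alpha_i<\sum m_i\tau_i .$$
So there is $i_0$ such that the numbers $\alpha_i/\tau_i$ with $i\le i_0$ are not all equal to one integer. By (R2), $a\ne b$. By (R1), the $\alpha_i$ are the integers of the cycles around $(a,b)$ for some lift. It remains to make $a$ and $b$ tame.

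Suppose that $a'$ is not persistent. We show that $a$ is tame. Let $c_j\ne a$ be close to $a$. It is eventually outside $E_k$. It is also eventually outside $E'_k$. This is clear if the discs $E_k'$ shrink to $b$. In the trapping case, if $c_j\in E'_k$ for all large $k$, then $b_k=b$, and (R2) makes $\rho_{c_jb}$ a constant integer on the first $i_0$ cycles. The same holds for $\rho_{ac_j}$, because $c_j$ is close to $a$. Then it holds for $\rho_{ab}$, which contradicts the choice of $i_0$. Therefore $\rho_{ab}(c_j)\in\{0,1\}$. By density and (R1), $\rho_{ab}$ takes only the values $0$ and $1$ on the fixed points near $a$.

Suppose that $a'$ is persistent. Then $a$ lies in an open disc $\Delta$ that is disjoint from $U\cup R^*$. By Lemma~\ref{l.tame} there is a tame fixed point $a''$ arbitrarily close to $a$. By (R2), applied inside $\Delta$, we may replace $a$ by $a''$ without changing any of the $\alpha_i$.

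The same two arguments apply to $b$.
\end{proof}

\section{Proof of Proposition~\ref{p.compact}}\label{s.compact}

We follow the strategy of Handel \cite{Handel} and of Franks, Handel and Parwani \cite{FHP}, which is to find invariant Nielsen classes and pass to covers. Their normal forms near infinite sets of fixed points require differentiability. Lemma~\ref{l.braided} takes their place, and Proposition~\ref{p.pair} makes the process stop.

\subsection{Good lifts}

Let $f$ be a homeomorphism of a plane $S$. Let $B$ be a non-empty compact invariant set that contains no fixed point, and let $W$ be an invariant component of $S\setminus B$. A lift $\wt f$ of $f|_W$ to the universal cover is \emph{good} if it has a fixed point and commutes with no non-trivial deck transformation.

The fixed points of a lift project onto a Nielsen class, which is open and closed in $\Fix(f)\cap W$. A lift that fixes a point over a point close to $\infty$ commutes with the deck transformation given by a large circle. How close depends only on $f$ and on a bound for $B$. This gives the first of the following facts, and the second is immediate.

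\smallskip
\noindent\textbf{(L1)} The fixed point set of a good lift is compact and projects injectively. It stays in a compact set during an isotopy relative to $B$, so its index does not change.

\smallskip
\noindent\textbf{(L2)} Suppose that each element of an abelian group has a lift that commutes with a given good lift. Then these lifts are unique, and they define an action of the group on the plane $\wt W$.

\smallskip
Let $\nu$ be an ergodic $f$-invariant probability measure on $B$. For $a\in\Fix(f)$, let $\rot(a)\in\RR/\ZZ$ be the mean rotation number of $\nu$ in the annulus $S\setminus\{a\}$, and put $\rot(\infty)=0$. We call $a$ \emph{linked} if $\rot(a)\ne0$. For any path $\delta$ from $a$ to $a'$, the difference $\rot(a)-\rot(a')$ is, up to sign, the $\nu$-mean of the winding number of the loop $\delta\cdot f(\delta)^{-1}$. This gives:

\smallskip
\noindent\textbf{(L3)} The linked points form a compact set. The number $\rot(a)$ depends only on the Nielsen class of $a$, and it is unchanged by isotopies relative to $B$. It vanishes if a lift that fixes a point over $a$ commutes with a non-zero power of a deck transformation given by a large circle.

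\smallskip
Apply Proposition~\ref{p.pair} to $\nu$. The number $\rot(a)-\rot(b)$ equals $\int\alpha\,d\nu\big/\int\tau\,d\nu$ modulo $1$, so it is not zero. Hence:

\smallskip
\noindent\textbf{(L4)} Linked points exist.

\smallskip
The key statement of this section is the following.

\begin{prop}\label{p.lift}
Let $G=H\times\langle f\rangle\cong\ZZ^n$ act on a plane $S$. Let $B\subset\Fix(H)$ be a compact $f$-minimal set with more than one point, and let $\nu$ be an ergodic measure on $B$.
\begin{enumerate}
\item There is a good lift of $f$ that commutes with a lift of each element of $G$.
\item There is a good lift of $f$ whose fixed points project to linked points, and which commutes with a lift of each element of some direct summand $H'$ of $H$ of corank at most $1$.
\end{enumerate}
\end{prop}

\subsection{Invariant discs}

In this subsection $G$, $B$ and $\nu$ are as in Proposition~\ref{p.lift}, $B$ is totally disconnected, and $W=S\setminus B$. So $B$ is finite or a Cantor set. The measure $\nu$ is $G$-invariant and has full support in $B$.

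A \emph{curve} is an isotopy class of simple closed curves in $W$ that enclose a non-empty proper subset of $B$. An \emph{invariant disc system} is a family of at least two disjoint closed discs that cover $B$ and whose boundaries are curves permuted by $G$. If $B$ is finite, small discs form such a system. So assume for now that $B$ is a Cantor set.

\begin{lem}\label{l.curve}
There is an invariant disc system if
\begin{enumerate}
\item[(i)] the images of some curve under $G$ are pairwise disjoint or equal, or
\item[(ii)] some curve is fixed by an element $u\in G\setminus H$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The images enclose clopen subsets of $B$ of the same positive measure, and these subsets are nested or disjoint. Nested ones are equal, and then the two curves are equal. So there are finitely many images, and they bound disjoint discs. These discs cover $B$ by minimality.

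(ii) Let $c$ be the curve. All its images under $G$ are fixed by $u$. By (i) we may assume that one of them crosses $c$. The two curves fill a subsurface on which some power $v=u^N$ is isotopic to the identity, by Theorem~\ref{t.Thurston}(1).

The element $v$ acts on $B$ as a non-zero power of $f$, so $B$ has only finitely many $v$-invariant clopen subsets. This bounds the number of holes of a compact connected essential subsurface on which $v$ is isotopic to the identity. Hence our subsurface lies in a maximal such subsurface $\Sigma$. If an image of $\Sigma$ under $G$ overlaps $\Sigma$ essentially, then $v$ is periodic on the subsurface that they fill, hence trivial on it. So the images of $\Sigma$ are pairwise disjoint or equal up to isotopy. Apply (i) to the boundary of a hole of $\Sigma$.
\end{proof}

\begin{lem}\label{l.braided}
Suppose that some $g\in H$ is not isotopic to the identity relative to some finite subset of $B$. Then there is an invariant disc system.
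\end{lem}

\begin{proof}
For a finite set $Y\subset B$, let $g_Y$ be the mapping class of $g$ on $\SS^2\setminus(Y\cup\{\infty\})$. It fixes all punctures, so each piece of its Thurston decomposition is the identity or pseudo-Anosov. If there is a pseudo-Anosov piece, keep one puncture from each complementary component of the piece. This gives a set $Y_0$ for which $g_{Y_0}$ is pseudo-Anosov. Otherwise $g_Y$ is a product of twists about disjoint curves.

\smallskip
\emph{Case 1: every $g_Y$ is a product of twists.} Choose $Y_0$ such that $g_{Y_0}$ has a twist curve. Choose $y,y',y''\in Y_0$ such that this curve separates $\{y,y'\}$ from $\{y'',\infty\}$, and call any curve with this separation property \emph{big}. Fix a simple closed curve $\gamma'\subset W$ that separates $\{y,y''\}$ from $\{y',\infty\}$. It crosses every big curve.

Cover $B$ by disjoint discs $D_i$ with boundaries in $W$, each containing at most one point of $Y_0$. Take them so small that $D_i$ and $g^3(D_i)$ avoid $\gamma'$. Let $Y_1\supset Y_0$ consist of one point of $B$ in each disc.

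Let $Y\supset Y_1$ be finite. Apply Theorem~\ref{t.Thurston}(4) to $g_Y^3$, $\partial D_i$ and $\gamma'$. It shows that the big twist curves of $g_Y$ do not cross any $\partial D_i$. So they lie in $S\setminus\bigcup D_i$, where they stay distinct when $Y\setminus Y_1$ is forgotten. Therefore they are the same curves as the big twist curves of $g_{Y_1}$. There is at least one of these, say $c$, because $g_{Y_0}$ has one.

Thus $c$ is a twist curve of $g_Y$ for every large finite $Y$. By conjugation the same holds for $k(c)$, for each $k\in G$. So $c$ and $k(c)$ are disjoint relative to every large finite subset of $B$, and hence in $W$. Apply Lemma~\ref{l.curve}(i).

\smallskip
\emph{Case 2: $g_{Y_0}$ is pseudo-Anosov,} with $Y_0=(y_1^0,\dots,y_m^0)$ and $m\ge3$.

\emph{Step 1: a limit configuration.} Consider a convergent sequence of $m$-tuples in $B$ on which $g$ is pseudo-Anosov. Its limit has all coordinates distinct or all equal. Otherwise a small circle around a multiple point would be a reducing curve.

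Suppose that $\mathrm{diam}\,f^j(Y_0)\to0$ as $j\to+\infty$. The class stays pseudo-Anosov when $y_1^0$ moves in a small neighbourhood $B_1$ of it in $B$. So the previous remark gives $\mathrm{diam}\,f^j(B_1)\to0$. Then $\nu$ has an atom and $B$ is finite, which is false.

Hence, for $j$ in an infinite set, $f^j(Y_0)$ tends to a tuple $Y=(y_1,\dots,y_m)$ of distinct points. Let $\theta_j$ be homeomorphisms that send $f^j(Y_0)$ to $Y$, fix $\infty$, and tend to the identity. The maps $g_j=\theta_jg\theta_j^{-1}$ tend to $g$. For large $j$ they represent the class $g_Y$, which is therefore pseudo-Anosov.

The map $\theta_{j'}f^{j'-j}\theta_j^{-1}$ conjugates $g_j$ to $g_{j'}$, so its class commutes with $g_Y$. By Theorem~\ref{t.Thurston}(2) and the pigeonhole principle, this class is a power $g_Y^l$ for some arbitrarily large $j<j'$. Put $u=f^{j'-j}g^{-l}\in G\setminus H$. Then $v=\theta_{j'}u\theta_j^{-1}$ is isotopic to the identity relative to $Y\cup\{\infty\}$, and it conjugates $g_j$ to $g_{j'}$.

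\emph{Step 2: an almost invariant function.} The construction is that of global shadowing \cite{Handel2,Fathi}. Let $w$ be the pseudo-Anosov representative of $g_Y$, with dilatation $\lambda$. Let $\mathcal X$ be the completion of the universal cover of $\SS^2\setminus(Y\cup\{\infty\})$ for its flat metric. The two transverse measures give pseudo-distances $d^\pm$ on $\mathcal X$, and lifts of $w^{\pm1}$ multiply $d^\pm$ by $\lambda$. There is $c_0>0$ such that $d^++d^-\ge c_0$ between distinct lifted punctures.

A lift $\wt g$ of $g$ is at bounded distance from a lift of $w$. So the limits
$$\ell^\pm(\wt x,\wt x')=\lim_{N\to\infty}\lambda^{-N}d^\pm\bigl(\wt g^{\pm N}\wt x,\wt g^{\pm N}\wt x'\bigr)$$
exist uniformly. They are continuous pseudo-distances, invariant under deck transformations, and equal to $d^\pm$ on lifted punctures. The map $\wt g$ multiplies $\ell^\pm$ by $\lambda^{\pm1}$. Put $\ell=\ell^++\ell^-$, fix a lift $\wt y_1$ of $y_1$, and define a continuous function on $\SS^2$ by
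$$\psi(x)=\inf\{\ell(\wt x,\wt y_1):\ \wt x\text{ over }x\}.$$

The same construction applied to $g_j$ gives functions $\psi_j$. The convergence above is uniform in $j$, so $\psi_j\to\psi$ uniformly. The map $v$ has a lift at bounded distance from the identity which fixes $\wt y_1$, so $\psi_{j'}\circ v=\psi_j$. Hence $\sup|\psi\circ u-\psi|$ is as small as we wish when $j$ and $j'$ are large.

\emph{Step 3: a curve fixed by $u$.} Put $r_0=c_0/2\lambda$. We claim that $\psi$ takes no value in $(0,r_0)$ on $B$. Let $x\in B$ have a lift with $\ell(\wt x,\wt y_1)<r_0$, and let $\wt g$ fix $\wt y_1$. Then $\wt g\wt x$ is another lift of $x$, within $c_0/2$ of $\wt y_1$. So it differs from $\wt x$ by a deck transformation that fixes $\wt y_1$. Thus $\ell^\pm(\wt x,\wt y_1)=\lambda^{\pm1}\ell^\pm(\wt x,\wt y_1)$, and $\psi(x)=0$.

For $0<r<r_0$, let $V_r$ be the component of $\{\psi<r\}$ that contains $y_1$. It contains no other puncture. Along a lift of a path in $V_r$, the nearby lift of $y_1$ is unique and does not change. So every loop in $V_r\setminus\{y_1\}$ is homotopic to a multiple of a small loop around $y_1$, and it does not separate $y_2$ from $\infty$. Let $\widehat V_r$ be the union of $V_r$ and the bounded components of its complement. It is an open disc that contains $y_1$ and not $y_2$, and $\psi=r$ on its frontier.

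The set $B$ is covered by finitely many connected open sets on which $\psi$ avoids $[r_0/3,2r_0/3]$. So the increasing family $B\cap\widehat V_r$ is constant on some interval $[r-\eta,r+\eta]$ inside this one. Choose $u$ with $|\psi\circ u-\psi|<\eta$, and such that $f^j(y_1^0)$ and its image $f^{j'}(y_1^0)$ both lie in $V_{r-\eta}$. Then
$$\widehat V_{r-\eta}\subset u(\widehat V_r)\subset\widehat V_{r+\eta}.$$
Let $c$ be a simple closed curve in $\widehat V_r$ that encloses $B\cap\widehat V_r$. Both $c$ and $u(c)$ lie in the open disc $\widehat V_{r+\eta}$ and enclose all the points of $B$ in it. So they are isotopic in $W$. Apply Lemma~\ref{l.curve}(ii).
\end{proof}

\subsection{Proof of Proposition~\ref{p.lift}}

Let $\widehat B$ be the union of $B$ and the bounded components of its complement. By minimality, $B=\partial\widehat B$.

Suppose that $\widehat B$ is connected, so that $B$ is connected. By (L4) there is a linked point. By (L3) it lies in a bounded component $W$ of $S\setminus B$, which is a disc. Then $f|_W$ is its own good lift, and $H$ preserves $W$ by the theorem of Brown and Kister. Both assertions follow.

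Otherwise collapse each component of $\widehat B$ to a point. By Moore's theorem we get a plane with an action of $G$, and the unbounded component $W$ of $S\setminus B$ is unchanged. So we may assume that $B$ is totally disconnected.

\smallskip
\emph{Case 1: there is no invariant disc system.} Then $B$ is a Cantor set. By Lemma~\ref{l.braided}, each $h\in H$ is isotopic to the identity relative to every finite subset of $B$. So it is isotopic to the identity relative to $B$, by \cite[Theorem 1]{BCLR}. It therefore has a lift to $\wt W$ that commutes with all deck transformations. This lift is unique, because $\pi_1(W)$ has trivial centre. Hence it commutes with every lift of $f$.

Let $\wt f$ fix a point over a linked point. Suppose that $\wt f$ commutes with a non-trivial deck transformation. By (L3), the corresponding loop is not a power of a large circle. The subsurface filled by this loop is $f$-invariant and has a boundary component that is a curve. This curve is fixed by a power of $f$, contrary to Lemma~\ref{l.curve}(ii). So $\wt f$ is good, and both assertions hold.

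\smallskip
\emph{Case 2: there is an invariant disc system.} Take one with the fewest discs, and collapse each disc to a marked point. The group $G$ gives a group of mapping classes of the marked plane, and $f$ permutes the marked points cyclically. This group is irreducible. Indeed the outermost curves of an invariant multicurve would give a system with fewer discs. By Theorem~\ref{t.Thurston}(3), the group is realized by a finite or virtually cyclic abelian group $\Gamma$ of homeomorphisms, which we call \emph{models}.

Let $z\in S$ be a fixed point of the model of $f$. It is not a marked point. The model is pseudo-Anosov or a non-trivial rotation, so $z$ has non-zero index. The lift of the model at $z$ has no other fixed point, fixes no lifted puncture, and commutes with no non-trivial deck transformation.

Isotope $f$, relative to $B$, to a map that permutes the discs and agrees with the model away from them. Let $\wt\Sigma\subset\wt W$ be a component of the preimage of the complement of the discs. The lift at a point of $\wt\Sigma$ over $z$ preserves $\wt\Sigma$ and none of its boundary lines. So a deck transformation that commutes with this lift preserves $\wt\Sigma$, and is trivial. By (L1), the corresponding lift $\wt f$ of $f$ has a fixed point, so it is good.

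Suppose that the model of $k\in G$ fixes $z$, and let $\wt k$ be the corresponding lift of $k$. The commutator of $\wt k$ and $\wt f$ is a deck transformation that preserves $\wt\Sigma$ and centralizes its stabilizer. So it is trivial.

For (1), it is now enough to find a fixed point $z$ of $\Gamma$. If $\Gamma$ has torsion, its torsion subgroup is a finite group of rotations of the plane, and we take their centre. Otherwise $\Gamma$ is cyclic. Its generator has a periodic orbit, so it has a fixed point by Brouwer's theorem.

For (2), apply (L4) to the model of $f$ and the orbit of marked points. This gives a linked point $z$. By (L3), the fixed points of $\wt f$ project to linked points. The group $H$ fixes all marked points, so its image in $\Gamma$ has no torsion and is trivial or infinite cyclic. Let $H'$ be the kernel of $H\to\Gamma$. \qed

\subsection{The induction}

We prove Proposition~\ref{p.compact} by induction on $n$. It is trivial for $n=0$. Assume that it holds for $n-1$.

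\begin{lem}\label{l.stop}
Let $n\ge2$, and let $G=G'\times\langle g\rangle\cong\ZZ^n$ act on a plane $S$. If $X=\Fix(G')$ is compact and non-empty, then $G$ has a fixed point.
\end{lem}

\begin{proof}
Suppose not, so that $X$ is disjoint from $\Fix(g)$. Call two points of $X$ \emph{equivalent} if they are joined by a path in $S\setminus\Fix(g)$ that is homotopic there, with fixed endpoints, to its image under each element of $G'$. Nearby points of $X$ are equivalent, so there are finitely many classes. Among all such actions of $G$ with no fixed point, take one with the fewest classes.

Let $\Lambda\subset X$ be a $g$-minimal set, with an ergodic measure $\nu$. It has more than one point. Apply Proposition~\ref{p.lift}(2) to $G'$, $g$ and $\Lambda$. After shrinking $H'$ if necessary, we can write $G'=H'\times\langle f\rangle$. The group $H_0=\langle g\rangle\times H'$ has rank $n-1$. By (L1) and (L2) it acts on a plane and preserves a non-empty compact set, namely the fixed point set of the good lift of $g$. By induction it has a fixed point there.

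So $H_0$ fixes a point of $S$ that is linked with $\nu$ for the map $g$. The set of such points is compact and $G$-invariant. It therefore contains an $f$-minimal set $B$, which has more than one point.

Apply Proposition~\ref{p.lift}(1) to $H_0$, $f$ and $B$. We get an action of $G$ on the universal cover $S'$ of a component of $S\setminus B$, in which $f$ acts by a good lift. This action has no fixed point. By (L1) and induction, the set $X'$ of fixed points of $G'$ in $S'$ is compact and non-empty, and it projects injectively into $X$.

Since $B\subset\Fix(g)$, paths and homotopies in $S\setminus\Fix(g)$ lift to $S'$ and avoid the fixed points of $g$ there. Hence the projection of $X'$ is a union of classes, and two points of $X'$ with equivalent projections are equivalent. By the choice of the action, $X'$ must project onto $X$.

Then $\Lambda$ lifts to a compact $g$-invariant subset of $S'$. Let $b\in B$. The projection $S'\to S\setminus\{b\}$ lifts to the universal cover of the annulus $S\setminus\{b\}$, and it carries the action of $g$ to a lift of $g$. This lift has a compact invariant set lying over $\Lambda$. So $\rot(b)=0$, although $b$ is linked.
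\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{p.compact}]
Write $G=H\times\langle f\rangle$. By induction, $Z$ preserves a non-empty compact set $K\subset\Fix(H)$. Let $B\subset K$ be an $f$-minimal set. If $B$ is a point, we are done.

Otherwise Proposition~\ref{p.lift}(1) gives an action of $G$ on a plane $\wt W$, in which $f$ acts by a good lift. This action has a fixed point. That is clear if $n=1$. If $n\ge2$, write $G=G'\times\langle g\rangle$ with $f\in G'$. By (L1) and induction, the fixed point set of $G'$ in $\wt W$ is compact and non-empty, and Lemma~\ref{l.stop} applies.

Let $a\in\Fix(G)$ be the projection of this fixed point. For each $z\in Z$, the point $z(a)$ is the projection of a fixed point of a good lift of $f$ relative to $z(B)$, and $z(B)\subset K$. As noted before (L1), this keeps $z(a)$ outside a neighbourhood of $\infty$ that depends only on $f$ and $K$. So the $Z$-orbit of $a$ is bounded.
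\end{proof}

\section*{Appendix. A common recurrent point is not enough}

Take a homeomorphism of the open annulus with a horseshoe conjugate to the full shift on two symbols. Choose it so that a lift $f$ to the plane makes $-1$ turn over one symbol and $2$ turns over the other. Let $T$ be the deck transformation and put $g=T^{-1}\circ f$. The maps $f$ and $g$ commute. They have no common fixed point, because $T$ has no fixed point.

Any finite word can be extended to a word whose total number of turns is zero. It can also be extended to one whose total number of turns equals its length. So, by Baire's theorem, a generic point of the horseshoe has arbitrarily close returns of both kinds. Its lifts are recurrent for $f$ and for $g$. Thus the invariant measure in Theorem~\ref{t.main} cannot be replaced by a point that is recurrent for each generator.

\end{document}
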